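\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{palatino}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks = true, citecolor = black]{hyperref}

\title{Endpoint results for $k$-plane transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
Let $17\log_2 n\le k<n$, and let $E\subset\R^n$ be a Borel set. We prove that the largest measure of a section of $E$ parallel to $V\in G(n,k)$ has $L^n$-norm at most $C|E|^{k/n}$, as a function of $V$. Both exponents are sharp. This settles the conjecture of Drury and Christ on mixed norm estimates for the $k$-plane transform in the range $k\ge 17\log_2 n$. The conjecture was previously known for $k\ge n/2$.
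\end{abstract}

\maketitle

\section{Introduction}

A set of small volume can have a large section by a line in every direction, as Besicovitch's construction shows. Planes of high dimension behave differently. In 1980, K. Falconer \cite{Fa} proved that if $k>n/2$ and $p>n/k$, then a compactly supported $L^p$-function on $\R^n$ is integrable over \emph{every} translate of almost every $k$-dimensional subspace. Soon afterwards, D. Oberlin and E. Stein \cite{OS} found the sharp mixed norm estimates for hyperplanes, and S. Drury \cite{Dr1,Dr2} and M. Christ \cite{Ch1} took up the same problem for general $k$.

Their conjecture reads as follows. Let $1\le k<n$, write $m=n-k$, and let $\gamma=\gamma_{n,k}$ be the invariant probability measure on the Grassmannian $G(n,k)$. The $k$-plane transform of $f$ is
\[
T_kf(V,x)=\int_{x+V}f\,d\calH^k,\qquad V\in G(n,k),\ x\in V^\perp .
\]
The inequality
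\begin{equation}\label{mixed}
\Big(\int_{G(n,k)}\|T_kf(V,\cdot)\|_{L^r(V^\perp)}^q\,d\gamma(V)\Big)^{1/q}\le C\|f\|_{L^p(\R^n)}
\end{equation}
is expected to hold whenever the necessary conditions
\begin{equation}\label{range}
1\le p<\frac nk,\qquad \frac np=k+\frac mr,\qquad 1\le q\le mp'
\end{equation}
are satisfied. For $k=1$ this would imply the Kakeya conjecture. In the present paper, we prove it for all $k\ge17\log_2n$.

By the work of Drury and Christ, the conjecture is true for $k\ge n/2$, and for general $k$ it is true when $p\le(n+1)/(k+1)$, see \cite{Ch1}. For many pairs $(n,k)$, R. Oberlin \cite{Ob} reached $p=n/(k+\frac34)$ in a local version of the problem, with non-sharp $q$ and $r$. For $k$ of order $\log n$, J. Bourgain \cite{Bo} showed that a set containing a translate of every $k$-plane has positive measure, and the condition was relaxed to $(1+\sqrt2)^{k-1}+k>n$ in \cite{Ob}. The estimates behind these two theorems need $p$ to be much larger than $n/k$. The recent advances on the Kakeya problem \cite{WZ,OA1,OA2} concern $\R^3$ and $\R^4$; for recent work on $k$-planes, see \cite{HLS,LPSW}. To our knowledge, the full range \eqref{range} was not known for any pair with $2\le k<n/2$.

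Our strategy has some resemblance to that of a paper of K. F\"assler and T. Orponen \cite{FO} on a different subject, the constancy of dimension under degenerate families of projections. They pass to a single scale $\delta$, cut the set into slices, and count in each slice the pairs of points lying in a common tube. The non-concentration needed for the count is extracted from one special projection, and the result is a bound for typical projections. We cut a set along its large $k$-dimensional sections, and count in each section the pairs lying on a common line. The non-concentration is again supplied by special projections, now the radial projections from $k$ well-placed points of the section. To obtain a scale-free inequality, we also need to analyse the sets for which the count is nearly sharp.

We will work at the endpoint $p=n/k$, $r=\infty$, that is, with the maximal operator
\[
M_kf(V):=\sup_{x\in V^\perp}\int_{x+V}|f|\,d\calH^k .
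\]
Lebesgue measure is denoted by $|E|$, and $E^\delta$ is the open $\delta$-neighbourhood of $E$. The pair count gives the following estimate, which is valid for all $k$. It has the sharp exponents, at the price of a loss that decays exponentially in $k$.

\begin{proposition}\label{p:disc}
Let $1\le k<n$ and $\beta>(m+1)k2^{1-k}$. Then, for all Borel sets $E\subset B(0,1)\subset\R^n$ and all $0<\delta\le1$,
\begin{equation}\label{disc}
\int_{G(n,k)}(M_k\chi_E)^n\,d\gamma\le C_{n,\beta}\,\delta^{-\beta}|E^\delta|^k .
\end{equation}
\end{proposition}

Once $\beta$ is smaller than a fixed negative power of $n$, the loss can be removed altogether. We use the Lorentz norm $\|f\|_{p,1}:=\int_0^\infty|\{|f|>t\}|^{1/p}\,dt$.

\begin{thm}\label{main1}
Let $17\log_2n\le k<n$. Then every Borel set $E\subset\R^n$ satisfies
\begin{equation}\label{endpoint}
\int_{G(n,k)}\sup_{x\in V^\perp}\calH^k(E\cap(x+V))^n\,d\gamma(V)\le C_n|E|^k .
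\end{equation}
Consequently, $\|M_kf\|_{L^n(\gamma)}\le C_n\|f\|_{n/k,1}$ for all Borel functions $f$.
\end{thm}

\begin{thm}\label{main2}
Let $17\log_2n\le k<n$. Then \eqref{mixed} holds for all $p,q,r$ satisfying \eqref{range}.
\end{thm}

Thin tubes show that the exponent $n$ in Theorem \ref{main1} cannot be increased. The Lorentz norm cannot be weakened either, since for a radially decreasing $f\geq 0$ the integral over any $k$-dimensional subspace is a constant multiple of $\|f\|_{n/k,1}$. We record two consequences.

\begin{cor}\label{c:main}
Let $17\log_2n\le k<n$.
\begin{itemize}
\item[(a)] If $f\in L^{n/k,1}(\R^n)$ is a Borel function, then for $\gamma$ almost every $V$ it is integrable over every translate of $V$, and $T_kf(V,\cdot)$ is continuous.
\item[(b)] For every Borel set $E\subset\R^n$ there is $V\in G(n,k)$ such that all translates of $V$ meet $E$ in $\calH^k$-measure at most $C_n|E|^{k/n}$.
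\end{itemize}
\end{cor}

Part (a) extends Falconer's theorem, with the same critical exponent. Part (b) is the linear form of the width-volume inequality. L. Guth \cite{Gu} proved that inequality with the fibres of a non-linear map in place of parallel planes, and derived the linear form for $k>n/2$ by Falconer's method. We have not optimised the constant $17$, and the conjecture remains open for smaller $k$, apart from the cases mentioned above.

\begin{remark}\label{open}
By outer regularity, monotone convergence and scaling, it is enough to prove \eqref{endpoint} for bounded open sets with $|E|=1$. The maximal functions below have analytic superlevel sets, so they are measurable.
\end{remark}

The notation $a\lesssim b$ means $a\le Cb$, where $C$ may depend on $n$ and on the auxiliary exponents $\beta$ and $\epsilon$. We write $a\asymp b$ if also $b\lesssim a$. Ellipsoids are closed and have non-empty interior, and a dyadic number is an integer power of $2$.

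\section{Acknowledgements}

The proof owes several ideas to earlier work. Halving a loss by passing from $k$-planes to $(k-1)$-planes, and absorbing it by $L^2$-smoothing, are due to Bourgain \cite{Bo}; see also \cite{Ob}. Counting tuples of points on planes is the method of Drury and Christ. The first step in Lemma \ref{l:section} is an affine form of Wolff's two-ends reduction \cite{Wo}. The description of near-extremal sets by convex bodies, and its use at an endpoint, follow the approach of Christ \cite{Ch2}, and the choice of a largest determinant in Lemma \ref{l:inverse} is related to \cite{Gre}. The clustering in Section \ref{s:clusters} is the ball-growing argument of \cite{Aw}, used much like the sparse families in \cite{Ta}.

\section{Proof for the discretised estimate}

Consider first a set $E$ containing a unit $k$-disc in every direction. Two points determine a line, so the lines having a unit segment in $E$ form a family of measure $\lesssim|E|^2$. Those with a typical direction $\theta$ then form a set in $\theta^\perp$ of measure $\lesssim|E|^2$, and this set contains a $(k-1)$-disc in every direction. A lower bound for its measure gives a lower bound for $|E|$, with half the loss. This is Bourgain's recursion. To run it with the exponents of \eqref{disc}, we must allow both the sections and the set of directions to be sparse, and we cannot afford to lose a power of either density.

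We begin with some notation. For $\theta\in S^{n-1}$, let $G_\theta$ be the set of $V\in G(n,k)$ containing $\theta$, and let $\gamma_\theta$ be its invariant probability measure. Write $S(V)=S^{n-1}\cap V$. Integration over spheres is always with respect to surface measure. By uniqueness of invariant measures,
\begin{equation}\label{flags}
\int_{G(n,k)}\int_{S(V)}\phi(V,\theta)\,d\theta\,d\gamma(V)=c\int_{S^{n-1}}\int_{G_\theta}\phi(V,\theta)\,d\gamma_\theta(V)\,d\theta .
\end{equation}
Polar coordinates in $x-y$ give, in any $\R^d$ with $d\ge2$,
\begin{equation}\label{pairs}
\iint\phi(x,y)\,dx\,dy=\frac12\int_{S^{d-1}}\int_{\theta^\perp}\iint\phi(z+s\theta,z+t\theta)|s-t|^{d-1}\,ds\,dt\,dz\,d\theta .
\end{equation}

We will use the inequality of Busemann--Straus \cite{BS} and Grinberg \cite{Gri}: every bounded Borel set $D\subset\R^n$ satisfies $\int\calH^k(D\cap V)^n\,d\gamma(V)\lesssim|D|^k$ (see \cite{Ga} for this generality). Note that it only concerns planes through the origin. For star-shaped $D$, it says that $w\mapsto\int_{S(V)}w$ maps $L^{n/k}(S^{n-1})$ to $L^n(\gamma)$. By \eqref{flags} and duality,
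\begin{equation}\label{grinberg}
Z(\Omega):=\int_{S^{n-1}}\gamma_\theta(\Omega)^{n/m}\,d\theta\lesssim\gamma(\Omega)^{(n-1)/m},\qquad\Omega\subset G(n,k).
\end{equation}

Given $\rho,\ell>0$ and a Borel set $A\subset\R^d$, we count the pairs on a line with the truncated function
\[
g_\theta[A](z):=\min\Big\{\ell^2,\ \iint_{|s-t|\ge\rho}\chi_A(z+s\theta)\chi_A(z+t\theta)\,ds\,dt\Big\},\qquad z\in\theta^\perp .
\]
The first lemma will be applied inside each section. Its content is that the truncation is harmless at the right level $\ell$.

\begin{lemma}\label{l:section}
Let $k\ge2$, $1\le\tau\le n$ and $0<\epsilon<1$. Let $A\subset B(0,1)\subset\R^k$ be a Borel set with $|A|\ge\lambda>0$. Then there are dyadic numbers $\lambda\lesssim\rho,\ell\lesssim1$ such that
\[
\int_{S^{k-1}}\Big(\int_{\theta^\perp}g_\theta[A]\Big)^\tau d\theta\gtrsim\lambda^{(1+\epsilon)(\tau+1)}\rho^{(1-k)\tau}\ell^{k(\tau-1)} .
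\]
\end{lemma}

\begin{proof}
Choose an ellipsoid $\calE$ for which $|A\cap\calE|/|\calE|^{\epsilon/2}$ is at least half of its supremum, and set $A'=A\cap\calE$. Comparison with the unit ball gives $|A'|\gtrsim\lambda|\calE|^{\epsilon/2}\ge\lambda|A'|^{\epsilon/2}$, so $|A'|\gtrsim\lambda^{1+\epsilon}$. Map $\calE$ affinely onto $B(0,1)$. Let $A''$ be the image of $A'$, and write $\sigma=|A''|\asymp|A'|/|\calE|$. The part of $B(0,1)$ within distance $\eta$ of a hyperplane $H$ lies in an ellipsoid of volume $\lesssim\eta$. Hence, by the choice of $\calE$,
\begin{equation}\label{twoends}
|A''\cap H^\eta|\lesssim\eta^{\epsilon/2}\sigma,\qquad\eta>0 .
\end{equation}
Let $\rho_0$ be the longest semi-axis of $\calE$, and let $e$ be the corresponding unit vector in the new coordinates. Since $A'\subset B(0,1)$, the set $A''$ lies in a slab of width $2/\rho_0$, and \eqref{twoends} forces $\rho_0\lesssim1$. Fix a constant $\eta\asymp1$ so small that $|A''\cap H^{3\eta}|\le10^{-k}\sigma/(2k)$ for all hyperplanes $H$.

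Let $C_1$ be a large constant. Call an ordered pair $(x,y)$ of distinct points of $A''$ \emph{rich} if the line through them meets $A''\setminus B(x,\eta)$ in length greater than $C_1\sigma^{1/k}$. We claim that the rich pairs have measure at most $\sigma^2/10$.

Suppose not. By Jensen's inequality, the tuples $(x_1,\ldots,x_k,y)$ with all $(x_i,y)$ rich have measure at least $10^{-k}\sigma^{k+1}$. By the choice of $\eta$, in at least half of them every point is at distance $\ge\eta$ from the affine span of its predecessors. So we may fix $x_1,\ldots,x_k$ for which the set $Y$ of admissible points $y$ has $|Y|\gtrsim\sigma$. Let $\pi_i(y)=(y-x_i)/|y-x_i|$. Polar coordinates centred at $x_i$ show that
\begin{equation}\label{radial}
\calH^{k-1}(\pi_i(Y))\lesssim\sigma/(C_1\sigma^{1/k}),\qquad1\le i\le k .
\end{equation}
Fix $y_0\in Y$, and let $b_0,b_1,\ldots,b_k$ be the barycentric coordinates relative to $y_0,x_1,\ldots,x_k$. Their gradients are $\lesssim1$, and $|b_0|\asymp1$ on $Y$. The projective map $\Phi=(b_1/b_0,\ldots,b_k/b_0)$ is therefore injective on $Y$, with Jacobian $\asymp1$. For $j\ne i$ and $y\in Y$,
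\[
\frac{b_j(y)}{b_0(y)}=\frac{\nabla b_j\cdot\pi_i(y)}{\nabla b_0\cdot\pi_i(y)},\qquad|\nabla b_0\cdot\pi_i(y)|\gtrsim1 .
\]
Thus the projection of $\Phi(Y)$ along the $i$th coordinate axis is a Lipschitz image of $\pi_i(Y)$. The Loomis--Whitney inequality \cite{LW} and \eqref{radial} give $\sigma^{k-1}\lesssim C_1^{-k}\sigma^{k-1}$. This is false for large $C_1$, and the claim follows.

Call $(x,y)$ \emph{good} if neither $(x,y)$ nor $(y,x)$ is rich, and $|(x-y)\cdot e|>2\eta$. The good pairs have measure at least $\sigma^2/2$. The balls $B(x,\eta)$ and $B(y,\eta)$ of a good pair are disjoint, so its line meets $A''$ in length at most $2C_1\sigma^{1/k}$.

Now return to the original coordinates, and choose dyadic $\rho\asymp\rho_0$ and $\ell\asymp\rho_0\sigma^{1/k}$ with $\rho\le2\eta\rho_0$ and $\ell\ge2C_1\rho_0\sigma^{1/k}$. Since $|\calE|\lesssim\rho_0^k$, we have $\lambda\lesssim|A'|^{1/k}\lesssim\ell\lesssim\rho\lesssim1$. A good pair satisfies $\rho\le|x-y|\le2\rho_0$, and its line meets $A'$ in length at most $\ell$. Its direction belongs to the set $\Theta$ of those $\theta\in S^{k-1}$ for which $\eta\rho_0\theta$ lies in the translate of $\calE$ centred at the origin. By polar coordinates,
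\[
\calH^{k-1}(\Theta)\lesssim|\calE|\rho_0^{-k}\asymp|A'|\ell^{-k} .
\]
Counting the good pairs with \eqref{pairs} and applying H\"older's inequality, we find
\[
|A'|^2\rho^{1-k}\lesssim\int_\Theta\int_{\theta^\perp}g_\theta[A]\,d\theta\lesssim\big(|A'|\ell^{-k}\big)^{1-1/\tau}\Big(\int_{S^{k-1}}\Big(\int_{\theta^\perp}g_\theta[A]\Big)^\tau d\theta\Big)^{1/\tau}.
\]
It remains to rearrange and to recall that $|A'|\gtrsim\lambda^{1+\epsilon}$.
\end{proof}

Keep $m$ fixed, and let $\mathbf P(k,\beta)$ be the statement that \eqref{disc} holds in $\R^{m+k}$. For $k\geq 2$, a function $h$ on $\theta^\perp$ and $V\in G_\theta$, set
\[
M_\theta h(V):=\sup_{z\in\theta^\perp}\int_{z+(V\cap\theta^\perp)}|h|\,d\calH^{k-1},\qquad h^\delta(z):=\sup_{|z'-z|<\delta}|h(z')| .
\]
Assume $\mathbf P(k-1,\beta)$, and let $h$ be a bounded Borel function vanishing outside the unit ball. We have $\{h^\delta>t\}=\{|h|>t\}^\delta$. Integrating over the level sets and using H\"older's inequality, we obtain, with $p_0:=(n-1)/(k-1)$,
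\begin{equation}\label{functions}
\int_{G_\theta}(M_\theta h)^{n-1}\,d\gamma_\theta\lesssim\delta^{-\beta}\|h^\delta\|_{p_0,1}^{n-1}\le\delta^{-\beta}(\sup|h|)^m\|h^\delta\|_1^{k-1}.
\end{equation}

The next lemma adds up the pair counts of the sections. A small $\epsilon>0$ is fixed, and $a\lessapprox b$ means $a\lesssim\delta^{-C\epsilon}b$, with $C$ depending only on $n$.

\begin{lemma}\label{l:recursion}
Let $k\ge2$, assume $\mathbf P(k-1,\beta)$, and write $N:=(k-2)n+k$. Let $E\subset B(0,1)$ be a Borel set, and let $0<\delta\le1$ and $\delta^k\le\lambda\lesssim1$. Then $\{M_k\chi_E>\lambda\}$ is a union of $\lessapprox1$ measurable sets $\Omega$, each of which satisfies
\begin{equation}\label{recursion}
\gamma(\Omega)^N\lambda^{2n(k-1)}\lessapprox\delta^{-\beta k}|E^\delta|^{2k(k-1)}Z(\Omega)^{m(k-2)} .
\end{equation}
\end{lemma}

\begin{proof}
Set $\tau:=k(n-1)/N\in[1,n-1]$. We will need the identities
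\begin{equation}\label{identities}
\frac{m(k-2)}N+\frac{k(k-1)}N=1,\qquad\tau-1=\frac{2m}N,\qquad\tau+1=\frac{2n(k-1)}N .
\end{equation}
For given $\rho$ and $\ell$, write $u(V,\theta):=M_\theta(g_\theta[E])(V)$. If $M_k\chi_E(V)>\lambda$, we apply Lemma \ref{l:section} to a section of $E$ parallel to $V$ with measure greater than $\lambda$. This shows that
\begin{equation}\label{lower}
\int_{S(V)}u(V,\theta)^\tau\,d\theta\gtrapprox\lambda^{\tau+1}\rho^{(1-k)\tau}\ell^{k(\tau-1)}
\end{equation}
for one of $\lessapprox1$ dyadic pairs $(\rho,\ell)$. Fix such a pair, and let $\Omega$ consist of those $V\in\{M_k\chi_E>\lambda\}$ which satisfy \eqref{lower}.

Put $w(\theta):=\|g_\theta[E^\delta]\|_1$. By \eqref{pairs},
\begin{equation}\label{wbound}
\int_{S^{n-1}}w(\theta)\,d\theta\lesssim\rho^{1-n}|E^\delta|^2 .
\end{equation}
Since $(g_\theta[E])^\delta\le g_\theta[E^\delta]$, H\"older's inequality and \eqref{functions} give
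\[
\int_{\Omega\cap G_\theta}u(V,\theta)^\tau\,d\gamma_\theta(V)\lesssim\gamma_\theta(\Omega)^{n(k-2)/N}\big(\delta^{-\beta}\ell^{2m}w(\theta)^{k-1}\big)^{k/N}.
\]
We integrate in $\theta$ and apply H\"older's inequality with the exponents in the first identity of \eqref{identities}. Together with \eqref{flags}, \eqref{lower} and \eqref{wbound}, this yields
\[
\gamma(\Omega)\lambda^{\tau+1}\rho^{(1-k)\tau}\ell^{k(\tau-1)}\lessapprox\big(\delta^{-\beta}\ell^{2m}\big)^{k/N}Z(\Omega)^{m(k-2)/N}\big(\rho^{1-n}|E^\delta|^2\big)^{k(k-1)/N}.
\]
The powers of $\rho$ and $\ell$ on the two sides agree. Cancelling them and taking $N$th powers gives \eqref{recursion}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:disc}]
We may assume that $E\ne\emptyset$, so $|E^\delta|\gtrsim\delta^n$. As $M_k\chi_E\lesssim1$, the statement $\mathbf P(1,m+1)$ is immediate. Let $k\ge2$ and assume $\mathbf P(k-1,\beta)$. Insert \eqref{grinberg} into \eqref{recursion}. Since $N-(n-1)(k-2)=2(k-1)$, we get
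\begin{equation}\label{first}
\gamma(\Omega)\lambda^n\lessapprox\delta^{-\beta k/(2k-2)}|E^\delta|^k .
\end{equation}
Sum this over the sets $\Omega$ and the dyadic numbers $\delta^k\le\lambda\lesssim1$. The remaining values of $M_k\chi_E$ contribute $\lesssim\delta^{kn}\lesssim|E^\delta|^k$ to the integral. As $\epsilon$ is arbitrary, $\mathbf P(k,\beta')$ holds for all $\beta'>\beta k/(2k-2)$. The proposition follows by induction, because $\prod_{i=2}^ki/(2i-2)=k2^{1-k}$.
\end{proof}

\section{Proofs for the endpoint and mixed norm estimates}

Let us describe how the loss $\delta^{-\beta}$ is removed. We refine \eqref{disc} by a factor that is small unless $E$ has a large piece in an ellipsoid of comparable volume. Then we split $E$ into parts $E_J$, where $E_J$ is covered by $J$ ellipsoids of volume $J$, but has little mass in any ellipsoid of volume $J/2$. The second property gains a factor $J^{-c}$. The first allows us to discretise at the scale $\delta=J^{-C}$. Both $1/c$ and $C$ are polynomial in $n$, whereas $\beta$ is exponentially small in $k$, so the gain wins when $k$ exceeds a multiple of $\log n$.

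Throughout this section $k\ge17\log_2n$. Then $n>64$, so $2^k\ge n^{17}>2^{12}n^{15}$. We fix
\begin{equation}\label{beta}
\beta:=2^{-12}n^{-13}>n^22^{-k}.
\end{equation}
Since $(m+1)(k-1)\le n^2/4$, Proposition \ref{p:disc} gives $\mathbf P(k-1,\beta')$ for some $\beta'<\beta$.

Write $X_\theta f(z):=\int f(z+t\theta)\,dt$ for the X-ray transform. With $p_0=(n-1)/(k-1)$ as before and $q_0:=n(n-1)/m$, define
\[
\|f\|_X:=\Big(\int_{S^{n-1}}\|X_\theta f\|_{L^{p_0,1}(\theta^\perp)}^{q_0}\,d\theta\Big)^{1/q_0}.
\]
This is a translation invariant seminorm, monotone on non-negative functions. Dilating a set $F$ by $R$ multiplies both $\|\chi_F\|_X$ and $M_k\chi_F$ by $R^k$.

\begin{lemma}\label{l:refined}
For all Borel sets $E\subset B(0,1)$ and all $0<\delta\le1$,
\[
\int(M_k\chi_E)^n\,d\gamma\lesssim\delta^{-\beta}|E^\delta|^{k/2}\|\chi_{E^\delta}\|_X^{n/2}.
\]
\end{lemma}

\begin{proof}
Let $\lambda$ and $\Omega$ be as in Lemma \ref{l:recursion}, applied with $\beta'$. We estimate $Z(\Omega)$ in a second way. For $V\in G_\theta$ we have $M_k\chi_E(V)=M_\theta(X_\theta\chi_E)(V)$, and $(X_\theta\chi_E)^\delta\le X_\theta\chi_{E^\delta}$. By Chebyshev's inequality and \eqref{functions},
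\[
\gamma_\theta(\Omega)\lesssim\lambda^{1-n}\delta^{-\beta'}\|X_\theta\chi_{E^\delta}\|_{p_0,1}^{n-1},
\]
whence $Z(\Omega)^m\lesssim\lambda^{-n(n-1)}\delta^{-\beta'n}\|\chi_{E^\delta}\|_X^{n(n-1)}$. Inserting this into \eqref{recursion} and taking $N$th roots gives
\[
\gamma(\Omega)\lambda^n\lessapprox\delta^{-\beta'}\big(|E^\delta|^k\big)^{\vartheta}\big(\|\chi_{E^\delta}\|_X^n\big)^{1-\vartheta},\qquad\vartheta:=\frac{2(k-1)}N\le\frac12 .
\]
By \eqref{first}, the same bound holds with $\vartheta$ replaced by $1$, and hence with $\vartheta$ replaced by $1/2$. Sum over $\Omega$ and $\lambda$ as before, with $\epsilon$ small. The values of $M_k\chi_E$ below $\delta^k$ are negligible, since $|E^\delta|\gtrsim\delta^n$ and $\|\chi_{E^\delta}\|_X\gtrsim\delta^k$ when $E\ne\emptyset$.
\end{proof}

We next pass from neighbourhoods to the set itself.

\begin{lemma}\label{l:smoothing}
Let $F$ be an open set contained in a ball of radius $R_0$, and let $\delta\le1$ be dyadic. Then
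\[
\|M_k\chi_F\|_{L^n(\gamma)}\lesssim\delta^{-\beta/n}|F|^{k/(2n)}\|\chi_F\|_X^{1/2}+R_0^k\,\delta^{1/(4n)} .
\]
\end{lemma}

\begin{proof}
By scaling, we may assume that $F\subset B(0,1/2)$ and $R_0=1/2$. Fix a smooth $\psi\ge0$ with integral one and support in $B(0,1/2)$. Let $\psi_\Delta(x)=\Delta^{-n}\psi(x/\Delta)$ and $f_\Delta=\chi_F*\psi_\Delta$. Since $F$ is open, $\chi_F\le\liminf_{\Delta\to0}f_\Delta$ everywhere. Fatou's lemma gives
\begin{equation}\label{telescope}
M_k\chi_F\le M_kf_\delta+\sum_{\Delta\le\delta}U_\Delta,\qquad U_\Delta(V):=\sup_{x}|T_k(f_{\Delta/2}-f_\Delta)(V,x)|,
\end{equation}
where the sum is over dyadic $\Delta$.

For dyadic $t\le1$, let $E_t=\{f_\delta>t/2\}\subset B(0,1)$. Then $f_\delta\le\sum_tt\chi_{E_t}$, and
\[
t\chi_{(E_t)^\delta}\lesssim\chi_F*\big(\delta^{-n}\chi_{B(0,2\delta)}\big).
\]
Minkowski's inequality shows that $|(E_t)^\delta|\lesssim|F|/t$ and $\|\chi_{(E_t)^\delta}\|_X\lesssim\|\chi_F\|_X/t$. By Lemma \ref{l:refined},
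\[
\|M_kf_\delta\|_{L^n(\gamma)}\lesssim\delta^{-\beta/n}|F|^{k/(2n)}\|\chi_F\|_X^{1/2}\sum_tt^{1/2-k/(2n)},
\]
and the sum converges.

Now fix $\Delta$ and write $h_\theta=X_\theta(f_{\Delta/2}-f_\Delta)$. These functions are uniformly bounded and vanish outside the unit ball. The Sobolev inequality on balls of radius $2\Delta$ gives $\|h_\theta^\Delta\|_2^2\lesssim\sum_{|\alpha|\le n}\Delta^{2|\alpha|}\|\partial^\alpha h_\theta\|_2^2$. The Fourier transform of $h_\theta$ is the restriction of that of $f_{\Delta/2}-f_\Delta$ to $\theta^\perp$, so
\[
\int_{S^{n-1}}\|h_\theta^\Delta\|_2^2\,d\theta\lesssim\int_{\R^n}|\widehat{\chi_F}(\xi)|^2\,\frac{(1+|\Delta\xi|)^{2n}|\hat\psi(\Delta\xi/2)-\hat\psi(\Delta\xi)|^2}{|\xi|}\,d\xi\lesssim\Delta .
\]
For $V\in G_\theta$ we have $U_\Delta(V)\le M_\theta h_\theta(V)\lesssim1$. Also $\|h_\theta^\Delta\|_1\lesssim\min\{1,\|h_\theta^\Delta\|_2\}$. Hence, by \eqref{flags} and \eqref{functions},
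\[
\int U_\Delta^n\,d\gamma\lesssim\int U_\Delta^{n-1}\,d\gamma\lesssim\Delta^{-\beta}\int_{S^{n-1}}\|h_\theta^\Delta\|_1^{k-1}\,d\theta\lesssim\Delta^{1/2-\beta}\le\Delta^{1/4}.
\]
The lemma follows from \eqref{telescope}.
\end{proof}

The gain comes from the following description of the sets with large X-ray norm.

\begin{lemma}\label{l:inverse}
Let $J\ge1$. Let $F\subset\R^n$ be a Borel set such that $|F|\le1$, and $|F\cap\calE|\le1/J$ for every ellipsoid $\calE$ of volume $J$. Then $\|\chi_F\|_X\lesssim J^{-1/n^5}$.
\end{lemma}

\begin{proof}
For $v\ne0$ and dyadic $\kappa\le1$, define
\[
F^v:=\Big\{x\in F:\int\chi_F(x+tv)\,dt\ge1\Big\},\qquad D_\kappa:=\{v:|F^v|\ge\kappa\}.
\]
The set $D_\kappa\cup\{0\}$ is star-shaped; let $s_\kappa(\theta)$ be its radial function. We have $|\{X_\theta\chi_F\ge s\}|\le|F^{s\theta}|/s$ and $1-1/p_0=n/q_0$. Therefore
\[
\|X_\theta\chi_F\|_{p_0,1}\lesssim\sum_\kappa\kappa^{1/p_0}\int_0^{s_\kappa(\theta)}s^{-1/p_0}\,ds\lesssim\sum_\kappa\kappa^{1/p_0}s_\kappa(\theta)^{n/q_0}.
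\]
Since $q_0/p_0=n(k-1)/m\ge2$, Minkowski's inequality gives
\begin{equation}\label{Xsum}
\|\chi_F\|_X\lesssim\sum_\kappa\big(\kappa^2|D_\kappa|\big)^{1/q_0}.
\end{equation}
For any $x$, polar coordinates centred at $x$ show that $\int_{S^{n-1}}(\int\chi_F(x+t\theta)\,dt)^n\,d\theta\lesssim|F|\le1$. In other words, $|\{v:x\in F^v\}|\lesssim1$. Integrating over $x\in F$, we obtain
\begin{equation}\label{D1}
|D_\kappa|\lesssim1/\kappa .
\end{equation}

For a second bound, assume that $|D_\kappa|>0$, and choose $v_0,\ldots,v_n$ independently and uniformly in $D_\kappa$. Let $F'=\bigcap_iF^{v_i}$. By Jensen's inequality, the expectation of $|F'|$ is at least $\kappa^{n+1}$. So the event $|F'|\ge\kappa^{n+1}/2$ has probability at least $\kappa^{n+1}/2$.

Almost surely, any $n$ of the vectors form a basis. Let $d$ be the absolute value of its determinant. In the coordinates of this basis, $F$ has measure at most $1/d$. Each coordinate line through a point of $F'$ meets $F$ in length at least one, so the coordinate projections of $F'$ have measure at most $1/d$. The Loomis--Whitney inequality gives $(|F'|/d)^{n-1}\le d^{-n}$. On the event above, all $n+1$ determinants are thus $\lesssim\kappa^{-n^2}$.

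By symmetry, with probability $\gtrsim\kappa^{n+1}$ this event occurs and the determinant omitting $v_0$ is the largest one. Then $v_0\in\{\sum_{i=1}^nt_iv_i:|t_i|\le1\}$ by Cramer's rule. Fixing suitable $v_1,\ldots,v_n$, we find an ellipsoid $K$, centred at the origin, with
\[
|K|\asymp\kappa^{-n^2}\qquad\text{and}\qquad|D_\kappa\cap K|\gtrsim\kappa^{n+1}|D_\kappa| .
\]
The hypotheses on $F$ and the number $|D_\kappa|$ are invariant under volume preserving linear maps. To estimate $|D_\kappa|$, we may therefore assume that $K=B(0,R)$, with $R\asymp\kappa^{-n}$. Then
\[
\kappa^{n+2}|D_\kappa|\lesssim\int_K\int_F\int\chi_F(x+tv)\,dt\,dx\,dv\asymp R^{n-1}\int_F\int_F|x-y|^{1-n}\,dy\,dx .
\]
The ball of volume $J$ centred at $x$ contributes $\lesssim J^{-1/n}$ to the inner integral, as it meets $F$ in measure at most $1/J$. Its complement contributes $\lesssim J^{-(n-1)/n}$. Together with \eqref{D1}, this proves
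\[
\kappa^2|D_\kappa|\lesssim\min\{\kappa,\ \kappa^{-n^2}J^{-1/n}\}.
\]
By \eqref{Xsum}, we get $\|\chi_F\|_X\lesssim J^{-1/(q_0n(n^2+1))}$, and $q_0n(n^2+1)\le n^5$.
\end{proof}

To apply Lemma \ref{l:smoothing} to a subset of an ellipsoid, we use the affine invariance of \eqref{endpoint}. If $g$ is a volume preserving linear map and $j_g(V)$ is its Jacobian on $V$, then
\begin{equation}\label{affine}
\int\phi(gV)\,j_g(V)^{-n}\,d\gamma(V)=\int\phi\,d\gamma,
\end{equation}
see \cite{FT,Gri}. As $M_k\chi_{gF}(gV)=j_g(V)M_k\chi_F(V)$, the norm $\|M_k\chi_F\|_{L^n(\gamma)}$ is unchanged by volume preserving affine maps.

We also need to know that very different ellipsoids rarely have large sections on the same plane. Let $R\calE$ denote the dilate of $\calE$ about its centre, and set
\begin{align*}
d(\calE,\calE')&:=\log\min\{R\ge1:\calE\subset R\calE'\text{ and }\calE'\subset R\calE\},\\
H_{\calE,\calE'}(V)&:=\sup_x\min\{\calH^k(\calE\cap(x+V)),\ \calH^k(\calE'\cap(x+V))\}.
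\end{align*}
The following elementary facts are proved in Appendix \ref{a:ellipsoids}.

\begin{proposition}\label{p:far}
The function $d$ is a metric. If $|\calE|=|\calE'|=J$ and $d(\calE,\calE')>\log R$, where $R\ge4$, then $\|H_{\calE,\calE'}\|_{L^n(\gamma)}\lesssim J^{k/n}R^{-1/(4n^2)}$.
\end{proposition}

\subsection{Proof of Theorem \ref{main1}}

By Remark \ref{open}, we may assume that $E$ is bounded and open, with $|E|=1$. We must show that $\|M_k\chi_E\|_{L^n(\gamma)}\lesssim1$.

\subsubsection{Decomposition into sets covered by few ellipsoids}
Set $\calR_1=E$. For $J=2,4,8,\ldots$, start with $\calR=\calR_{J/2}$ and repeat the following step for as long as possible. Choose an ellipsoid $\calE_i$ of volume $J$ with $|\calR\cap\calE_i|>1/J$, set $F_i=\calR\cap\operatorname{int}\calE_i$, and replace $\calR$ by $\calR\setminus\calE_i$. There are at most $J$ steps. Let $E_J=\bigcup_iF_i\subset\calR_{J/2}$, and let $\calR_J$ be the set that remains.

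All these sets are open, and $\calR_J$ satisfies the hypotheses of Lemma \ref{l:inverse} with parameter $J$. (This includes $J=1$.) Since $\calR_J\subset E$ stays in a fixed ball, Lemma \ref{l:smoothing} shows that $\|M_k\chi_{\calR_J}\|_{L^n(\gamma)}\to0$: let first $J\to\infty$, then $\delta\to0$. The boundary of an ellipsoid meets every $k$-plane in an $\calH^k$-null set, so
\[
\|M_k\chi_E\|_{L^n(\gamma)}\le\sum_J\|M_k\chi_{E_J}\|_{L^n(\gamma)} .
\]
It therefore suffices to prove
\begin{equation}\label{goal}
\|M_k\chi_{E_J}\|_{L^n(\gamma)}\lesssim J^{-1/(4n^5)}\log J .
\end{equation}
Fix $J$, and set
\[
a:=16n^2,\qquad L:=8n^5,\qquad b:=4n^2aL=512n^9,\qquad R:=J^a,\qquad\delta:=J^{-b}.
\]

\subsubsection{Finding separated clusters}\label{s:clusters}
We claim that the ellipsoids $\calE_i$ can be divided into $\lesssim J^{1/L}\log J$ \emph{layers}, and each layer into \emph{clusters}, with two properties:
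\begin{itemize}
\item[(i)] each cluster lies in a $d$-ball of radius $L\log R$ centred at one of its members;
\item[(ii)] ellipsoids in different clusters of one layer are at $d$-distance greater than $\log R$.
\end{itemize}
To build a layer, declare all unassigned ellipsoids available, and pick one of them. Let $n_t$ be the number of available ellipsoids within distance $t\log R$ of it. Since $n_0\ge1$ and $n_L\le J$, there is an integer $0\le t<L$ with $n_{t+1}\le J^{1/L}n_t$. Let the $n_t$ ellipsoids form a cluster, and make all the $n_{t+1}$ ellipsoids unavailable. Repeat until none is available. The resulting layer satisfies (i) and (ii), and contains at least a fraction $J^{-1/L}$ of the unassigned ellipsoids. Iterating this construction proves the claim.

\subsubsection{Concluding the proof of Theorem \ref{main1}}
Fix a layer. For each of its clusters $\nu$, let $F^\nu$ be the union of the corresponding sets $F_i$, and let $F=\bigcup_\nu F^\nu$. Given a $k$-plane, choose the ellipsoid $\calE_i$ of the layer with the largest section by that plane. The section of any other $\calE_{i'}$ in the layer has measure at most $H_{\calE_i,\calE_{i'}}(V)$, where $V$ is the direction of the plane. Hence
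\begin{equation}\label{layer}
M_k\chi_F\le\max_\nu M_k\chi_{F^\nu}+\sum H_{\calE_i,\calE_{i'}},
\end{equation}
where the sum is over pairs from different clusters. By (ii) and Proposition \ref{p:far}, this sum has $L^n$-norm $\lesssim J^2\cdot J\cdot R^{-1/(4n^2)}=J^{-1}$.

By (i), each $F^\nu$ lies in an ellipsoid of volume $JR^{Ln}$. A volume preserving affine map takes this ellipsoid to a ball of radius $R_0\asymp J^{1/n+aL}$. Since $F^\nu\subset\calR_{J/2}$, the image of $F^\nu$ satisfies the hypotheses of Lemma \ref{l:inverse} with parameter $J/2$. By \eqref{affine} and Lemma \ref{l:smoothing},
\[
\|M_k\chi_{F^\nu}\|_{L^n(\gamma)}\lesssim\delta^{-\beta/n}J^{-1/(2n^5)}|F^\nu|^{k/(2n)}+R_0^k\,\delta^{1/(4n)} .
\]
There are at most $J$ clusters, and $\sum_\nu|F^\nu|^{k/2}\le1$ because the sets $F^\nu\subset E$ are disjoint. Summing $n$th powers, we get
\[
\big\|\max_\nu M_k\chi_{F^\nu}\big\|_{L^n(\gamma)}\lesssim\delta^{-\beta/n}J^{-1/(2n^5)}+J^{1/n}R_0^k\,\delta^{1/(4n)} .
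\]
By \eqref{beta}, we have $\delta^{-\beta/n}=J^{1/(8n^5)}$. In the last term, the exponent of $J$ is
\[
(k+1)/n+aLk-aLn\le1-aL\le-1 .
\]
Thus \eqref{layer} gives $\|M_k\chi_F\|_{L^n(\gamma)}\lesssim J^{-3/(8n^5)}$. Summing over the $\lesssim J^{1/(8n^5)}\log J$ layers yields \eqref{goal}, and hence \eqref{endpoint}. The bound for functions follows from $M_kf\le\int_0^\infty M_k\chi_{\{|f|>t\}}\,dt$. \qed

\subsection{Proofs of Corollary \ref{c:main} and Theorem \ref{main2}}

Part (b) of the corollary is immediate from \eqref{endpoint}. For part (a), choose continuous compactly supported functions $f_j$ with $\sum_j\|f-f_j\|_{n/k,1}<\infty$. By Theorem \ref{main1}, $M_k(f-f_j)(V)\to0$ for almost every $V$. For such $V$, the function $f$ is integrable over all translates of $V$, and $T_kf(V,\cdot)$ is the uniform limit of the continuous functions $T_kf_j(V,\cdot)$.

We turn to Theorem \ref{main2}. As $\gamma$ is a probability measure, we may assume that $q=mp'$. Christ \cite{Ch1} proved \eqref{mixed} under the conditions \eqref{range} for $p\le p_1:=(n+1)/(k+1)$. So let $p_1<p<n/k$. Identify the spaces $V^\perp$ with $\R^m$ by a Borel family of isometries. Christ's estimate at $p_1$ and Theorem \ref{main1} show that
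\[
T_k\colon L^{p_1}\to L^{n+1}(\gamma;L^{n+1}(\R^m)),\qquad T_k\colon L^{n/k,1}\to L^n(\gamma;L^\infty(\R^m))
\]
are bounded. Strong measurability in the second space follows from the approximation above.

Write $1/p=(1-\vartheta)/p_1+\vartheta k/n$. The relations $n/p=k+m/r$ and $q=mp'$ are affine in $(1/p,1/q,1/r)$ and hold at both endpoints. Hence
\[
\frac1q=\frac{1-\vartheta}{n+1}+\frac\vartheta n,\qquad\frac1r=\frac{1-\vartheta}{n+1}.
\]
The Lions--Peetre theorem \cite[Theorem 1.18.4]{Tr} states that, for this value of $q$,
\[
(L^{n+1}(A_0),L^n(A_1))_{\vartheta,q}=L^q((A_0,A_1)_{\vartheta,q})
\]
for any Banach couple $(A_0,A_1)$. Real interpolation therefore gives $T_k\colon L^{p,q}\to L^q(\gamma;L^{r,q}(\R^m))$. Finally $p\le q\le r$, so $L^p\subset L^{p,q}$ and $L^{r,q}\subset L^r$. This proves \eqref{mixed}. \qed

\appendix

\section{Sections of distant ellipsoids}\label{a:ellipsoids}

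\begin{proof}[Proof of Proposition \ref{p:far}]
For the first statement, only the triangle inequality needs checking. Write $\calE'=z'+K'$ and $\calE''=z''+K''$, with $K'$ and $K''$ centred at the origin. If $\calE'\subset R'\calE''$, then $K'\subset R'K''$ by symmetry and convexity. For $R\ge1$, it follows that $R\calE'=\calE'+(R-1)K'\subset z''+RR'K''$. So $\calE\subset R\calE'$ and $\calE'\subset R'\calE''$ imply $\calE\subset RR'\calE''$, as required.

For the second statement, we may assume that $\calE'\not\subset R\calE$. By \eqref{affine} and scaling, we may also assume that $\calE=B(0,1)$. Then $H:=H_{\calE,\calE'}\lesssim1$, and we have to show that $\int H^n\,d\gamma\lesssim R^{-1/(4n)}$. Let $z$ be the centre of $\calE'$, and let $a_1\le\cdots\le a_n$ be its semi-axes. Their product is one, and $|z|+a_n>R$.

Suppose first that $a_n\le R^{1/2}$, so that $|z|\ge R/2$. If a translate of $V$ meets both ellipsoids, then $\dist(z/|z|,V)\lesssim R^{-1/2}$. Such subspaces have measure $\lesssim R^{-m/2}$, which is sufficient.

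Suppose next that $a_n>R^{1/2}$. Then
\[
a_1\cdots a_k\le(a_1\cdots a_{n-1})^{k/(n-1)}\le R^{-1/(2n)} .
\]
Let $V_0$ be the span of the $k$ shortest axes, and let $j(V)$ be the Jacobian of the orthogonal projection $V\to V_0$. Projecting the sections of $\calE'$ to $V_0$ shows that $H(V)j(V)\lesssim a_1\cdots a_k$. Consequently,
\[
\int H^n\,d\gamma\lesssim\int H^{1/2}\,d\gamma\lesssim R^{-1/(4n)}\int j(V)^{-1/2}\,d\gamma(V).
\]
To see that the last integral is finite, realise $V$ as the column space of a standard Gaussian $(n\times k)$-matrix $\Gamma$. Let $\Gamma_0$ be the $(k\times k)$-matrix obtained by projecting the columns to $V_0$. Then $|\det\Gamma_0|=j(V)\det(\Gamma^{\mathrm T}\Gamma)^{1/2}$, and the two factors are independent by rotation invariance. The variable $|\det\Gamma_0|$ is a product of independent $\chi$-distributed variables, each with at least one degree of freedom, so it has a finite moment of order $-1/2$. The same is then true of $j(V)$.
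\end{proof}

\end{document}
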